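\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Kellogg's theorem at a non-perpendicular free boundary]{Kellogg's theorem for critical points of conformally invariant energies at a non-perpendicular free boundary}
\author{Claude}
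\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $W^{1,2}$ critical point of the energy $\int\frac12|\nabla u|^2+u^*\omega$, with free boundary on a $\CC^2$ submanifold $S$, is $\CC^{1,\alpha}$ up to the boundary, provided the restriction of $\omega$ to $S$ has norm less than one. It is $\CC^{k,\alpha}$ if the data are smooth enough. The dimensions are arbitrary, and the map is not assumed to be continuous, minimizing or conformal. Earlier results required either a right contact angle or continuity of the map. In particular, capillary surfaces of finite energy and bounded mean curvature are regular for every contact angle in $(0,\pi)$. The proof rests on the fact that the Hopf differential is holomorphic and real on the boundary. Examples show that neither this structure nor the bound on $\omega$ can be omitted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main result}

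In what follows $z=x+iy$, $\D(z,r)$ is an open disk, $\D_r=\D(0,r)$, and $I_r=(-r,r)$. The superscript $+$ denotes intersection with the upper half-plane. Our problem is local and conformally invariant, so we work in $\D_1^+$, with $I_1$ as the free boundary. A dot denotes the complex \emph{bilinear} product in $\C^n$.

Let $S\subset N$ be submanifolds of $\R^n$, and let $\omega$ be a $2$-form on $\R^n$. We write $\omega_p(v,w)=v\cdot\B(p)w$, where $\B(p)\in\so(n)$. For maps $u\in W^{1,2}(\D_1^+,N)$ with $u\in S$ a.e.\ on $I_1$, consider the energy
\begin{equation}\label{energy}
\E[u]=\int_{\D_1^+}\tfrac12|\nabla u|^2+\omega_u(u_x,u_y).
\end{equation}
By a theorem of Gr\"uter \cite{Gr}, this is the general form of a conformally invariant energy of quadratic growth.

Let $\T_r$ be the set of all $\varphi\in W^{1,2}\cap L^\infty(\D_r^+,\R^n)$ that vanish near $\{|z|=r\}$. We call $u$ a \emph{critical point} if
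\begin{equation}\label{critical}
\int\nabla u\cdot\nabla\varphi+(\partial_\varphi\omega)_u(u_x,u_y)+\omega_u(\varphi_x,u_y)+\omega_u(u_x,\varphi_y)=0
\end{equation}
for all $\varphi\in\T_1$ such that $\varphi\in T_uN$ a.e.\ in $\D_1^+$ and $\varphi\in T_uS$ a.e.\ on $I_1$. For a critical point, the distribution $\Delta u$ is an integrable function and, for some constant $L$,
\begin{equation}\label{inner}
|\Delta u|\le L|\nabla u|^2,\qquad \Delta u\cdot u_x=\Delta u\cdot u_y=0\qquad\text{a.e.}
\end{equation}
The second condition is the pointwise form of the statement that the Hopf differential $\mathrm{Hopf}(u)=u_z\cdot u_z$ is holomorphic. Formally, the boundary condition is
\begin{equation}\label{formal}
u\in S,\qquad \Pi u_y=\Pi\,\B(u)u_x\qquad\text{on }I_1,
\end{equation}
where $\Pi$ is the orthogonal projection onto $T_uS$. It gives $u_x\cdot u_y=0$, so $\mathrm{Hopf}(u)$ is real on $I_1$. If $\omega$ vanishes on $TS$, then $u$ meets $S$ perpendicularly. In general it does not.

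\subsection{Admissible boundary conditions}
A submanifold of $\R^n$ will be called \emph{regular} if it is of class $\CC^2$, is closed as a subset, has no boundary, and has a tubular neighborhood of uniform width. Compact $\CC^2$ submanifolds without boundary are regular, and so are affine subspaces, including $\R^n$.

The pair $(S,\B)$ is \emph{admissible} if $S$ is regular, $\B\colon\R^n\to\so(n)$ is bounded and Lipschitz, and the operator norms satisfy
\begin{equation}\label{kappa}
\kappa:=\sup_{p\in S}\|\Pi(p)\B(p)\Pi(p)\|<1 .
\end{equation}
If $S\subset\R^3$ is a surface with unit normal $\nu$ and $\omega(v,w)=Q\cdot(v\wedge w)$, then $\kappa=\sup_S|Q\cdot\nu|$. Thus \eqref{kappa} is the classical condition that the contact angle stay away from $0$ and $\pi$.

For $v\in W^{1,2}(\D_r^+,\R^n)$ and $\chi\in\T_r$ put
\[
J(v,\chi)=\int_{\D_r^+}v_x\cdot\chi_y-v_y\cdot\chi_x .
\]
This integral depends only on the traces of $v$ and $\chi$ on $I_r$. It equals $-\int_{I_r}v_x\cdot\chi$ if $v$ is $\CC^1$ up to $I_r$. We say that $u$ satisfies \eqref{formal} \emph{weakly} if $u\in S$ a.e.\ on $I_1$ and
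\begin{equation}\label{weak}
\int_{\D_1^+}(\nabla u\cdot\nabla\varphi+\Delta u\cdot\varphi)+J(u,\B(u)\varphi)=0
\end{equation}
for all $\varphi\in\T_1$ with $\varphi\in T_uS$ a.e.\ on $I_1$.

Interior continuity of all critical points of \eqref{energy} was conjectured by Hildebrandt. It was proved by H\'elein for $\omega=0$, see \cite{He}, and by Rivi\`ere \cite{Ri} in general. At a free boundary the following is known.

\begin{proposition}\label{known}
Let $u$ be a critical point of \eqref{energy}.

{\rm(a)} {\rm(Schikorra \cite{Sc})} If the data are smooth and the boundary condition is the perpendicular one, then $u$ is H\"older continuous up to $I_1$.

{\rm(b)} {\rm(M\"uller \cite{Mu1})} Let $N=\R^3$, let $S$ be a $\CC^2$ surface and let $|Q\cdot\nu|<1$ on $S$. If $u$ is conformal and \emph{continuous up to $I_1$}, then $u$ is $\CC^{1,\alpha}$ up to $I_1$.
\end{proposition}

Part (a) goes back to Gr\"uter, Hildebrandt and Nitsche \cite{GHN1} and Dziuk \cite{Dz} for minimal surfaces, to \cite{GHN2} for surfaces of constant mean curvature, and to Scheven \cite{Sch} for harmonic maps. See also \cite{DR,SZ}. Part (b) applies to minimizers, whose study began with Hildebrandt and J\"ager \cite{HJ}.

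These results leave open the free boundary form of Hildebrandt's problem: \emph{is every critical point continuous up to a non-perpendicular free boundary?} Continuity is a hypothesis in \cite{Mu1,Mu2}, and we know of no result that removes it for a general contact angle. The answer is affirmative in all dimensions, as a consequence of the following main result.

\begin{theorem}\label{main}
Let $(S,\B)$ be admissible. Suppose that $u\in W^{1,2}(\D_1^+,\R^n)$ satisfies \eqref{inner}, and satisfies \eqref{formal} weakly. Then $u\in W^{2,p}(\D_r^+)$ for all $p<\infty$ and $r<1$. In particular, $u$ is $\CC^{1,\alpha}$ up to $I_1$ for all $\alpha<1$, and \eqref{formal} holds pointwise.

If $u$ is not constant, then for every $x_0\in I_1$ there are an integer $m\ge0$ and a vector $c\in\C^n\setminus\{0\}$ such that
\begin{equation}\label{expansion}
u_z=(z-x_0)^m(c+o(1)),\qquad z\to x_0 .
\end{equation}
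\end{theorem}

\begin{theorem}\label{variational}
Let $S\subset N$ be regular submanifolds of $\R^n$. Let $\omega$ be a $\CC^1$ form which is bounded together with its first derivatives and satisfies \eqref{kappa}. Then the conclusions of Theorem~\ref{main} hold for every critical point $u$ of \eqref{energy}. If moreover $S,N\in\CC^{k,\alpha}$ and $\omega\in\CC^{k-1,\alpha}$, where $k\ge2$ and $0<\alpha<1$, then $u$ is $\CC^{k,\alpha}$ up to $I_1$.
\end{theorem}

\begin{corollary}\label{capillary}
Let $S\subset\R^3$ be a compact $\CC^2$ surface without boundary, with unit normal $\nu$. Let $\vartheta\colon S\to(0,\pi)$ be Lipschitz and let $H\in L^\infty(\D_1^+)$. Every weak $W^{1,2}$ solution of
\[
\Delta u=2H\,u_x\wedge u_y\ \text{ in }\D_1^+,\qquad u\in S,\quad \Pi u_y=\cos\vartheta(u)\;\nu(u)\wedge u_x\ \text{ on }I_1
\]
is $\CC^{1,\alpha}$ up to $I_1$ for all $\alpha<1$. If it is conformal and not constant, then its boundary branch points are isolated, and at all other points of $I_1$ its normal makes the angle $\vartheta$ with $\nu$.
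\end{corollary}

\begin{remark}\label{point}
Suppose that $u\in W^{1,2}$ satisfies \eqref{inner}, is $\CC^1$ up to $I_1\setminus\{0\}$, and satisfies \eqref{formal} there. Multiplying $\varphi$ by logarithmic cut-off functions, we see that \eqref{weak} holds. Hence Theorem~\ref{main} also removes isolated boundary singularities of finite energy.
\end{remark}

\begin{remark}
Condition \eqref{kappa} is sharp. Take $S=N=\R^3$ and $\B(p)w=b(p)\wedge w$, where
\[
b(p)=(\lambda\cos p_2,\,-\lambda\sin p_2,\,1+\lambda\cos p_2\sin p_3).
\]
Define $u$ in $\D_{1/4}^+$ by $u_1+iu_2=\log\log(1/z)$ and $u_3=0$. This map is harmonic, conformal, of finite energy, and unbounded. We have $u_y=e_3\wedge u_x$. On the real axis $u_x$ is parallel to $(\cos u_2,-\sin u_2,0)$, so $u_y=b(u)\wedge u_x$ there. Also $\operatorname{div}b=0$ on $\{p_3=0\}$. By Remark~\ref{point} and identity \eqref{cartan} below, $u$ is a critical point.

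For $\lambda=0$ we have $\kappa=1$. For $\lambda>1$ we have $|b|>1$ everywhere, so $\pm i$ is never an eigenvalue of $\B$, and \eqref{formal} satisfies the Lopatinskii--Shapiro condition. \emph{Thus ellipticity of the boundary condition cannot replace \eqref{kappa}.}
\end{remark}

\subsection{Organization of the paper and outline of the proof}
Section~\ref{aux} collects auxiliary results. H\"older continuity is proved in Section~\ref{holder}, Theorem~\ref{main} in Section~\ref{smooth}, and Theorem~\ref{variational} in Section~\ref{higher}. The proof of the key lemma is postponed to Section~\ref{keysec}. Section~\ref{last} contains a counterexample and a conjecture.

The plan comes from Kalaj's extension of Kellogg's theorem to energy minimizing diffeomorphisms of doubly connected surfaces \cite{Ka}. In that setting $S$ is a curve. Kalaj shows that the component of the map normal to $S$ is more regular than the map is known to be. He then uses the Hopf differential, and a square root, to treat the tangential component.

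We follow the same two steps, although our map is not known to be continuous and has many tangential components. First, the gradient of the normal component is bounded in $L^2$ by a Morrey norm $M$ built from $L^1$ averages of $\nabla u$. Second, put $B=\Pi\B\Pi$. By \eqref{formal}, complex conjugation acts on the boundary values of $\Pi u_z$ through the matrix $(1+iB)(1-iB)^{-1}$. This matrix is complex orthogonal, which expresses the reality of the Hopf differential. Under \eqref{kappa} it has the complex orthogonal square root
\begin{equation}\label{Lambda}
\Lambda=(1+B^2)^{-1/2}(1+iB).
\end{equation}
So $V=\Lambda\Pi u_z$ is real on the boundary. Because the Hopf differential is holomorphic, $V$ solves a $\bar\partial$-system with an antisymmetric coefficient, up to an error controlled by the normal component. After a real rotation, this coefficient becomes the derivative of a function which vanishes on the boundary. Hardy's inequality then gives the decay of $M$.

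Several tools are borrowed. The minimizing gauge is due to H\'elein \cite{He}, in the form given in \cite{Sc0}. For the $\bar\partial$ form of the equations see \cite{He,Sh}. The estimate of the distance to $S$ is used in \cite{GHN1,Sch}. Hardy's inequality is combined with a gradient bound, for another purpose, in \cite{LP}. The matrix $1+B^2$ is familiar in physics as the open string metric \cite{SW}.

\section{Auxiliary results}\label{aux}

The letter $C$ denotes constants that depend only on $n$, $L$, $S$ and $\B$, unless we indicate otherwise. We write $\so(n,\C)$ for the complex matrices with $a^T=-a$.

\subsection{The Hopf differential and interior estimates}

\begin{lemma}\label{anti}
If $u$ satisfies \eqref{inner}, then $u_{z\bar z}=a_0u_z$ a.e., where $a_0$ takes values in $\so(n,\C)$ and $|a_0|\le C|\nabla u|$.
\end{lemma}

\begin{proof}
Put $F=u_z$ and $w=u_{z\bar z}$. Where $F=0$ we have $w=0$, and we set $a_0=0$. Elsewhere let $a_0=(w\bar F^T-\bar Fw^T)/|F|^2$. Since $w\cdot F=0$, we get $a_0F=w$.
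\end{proof}

We use the following quantitative form of Rivi\`ere's theorem.

\begin{proposition}[{\cite[Theorem 1.1]{ST}}]\label{ST}
Let $1<p<2$. There are $\eta,C>0$, depending on $p$ and $n$, with the following property. If $\Omega_1,\Omega_2\in L^2(\D_1,\so(n))$ have norms at most $\eta$, and $u\in W^{1,2}(\D_1,\R^n)$ is a weak solution of $-\Delta u=\Omega_1u_x+\Omega_2u_y$, then
\[
\|u\|_{W^{2,p}(\D_{3/4})}\le C\|u\|_{L^1(\D_1)}.
\]
\end{proposition}

\begin{lemma}\label{interior}
There is $\varepsilon_0>0$ such that, if $u$ satisfies \eqref{inner} in $\D(z,r)$ and $\|\nabla u\|_{L^2(\D(z,r))}\le\varepsilon_0$, then $u\in\CC^1(\D(z,r/2))$ and
\[
\sup_{\D(z,r/2)}|\nabla u|\le\frac{C}{r^2}\int_{\D(z,r)}|\nabla u| .
\]
\end{lemma}

\begin{proof}
We may assume that the disk is $\D_1$ and that $u$ has mean zero. Put $\mu=\int_{\D_1}|\nabla u|\le C\varepsilon_0$. Taking real parts in Lemma~\ref{anti} gives
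\[
\Delta u=2(\re a_0)u_x+2(\im a_0)u_y .
\]
Proposition~\ref{ST} with $p=3/2$, together with the Poincar\'e and Sobolev inequalities, gives $\|\nabla u\|_{L^6(\D_{3/4})}\le C\mu$. Hence $\|\Delta u\|_{L^3(\D_{3/4})}\le C\mu^2\le C\mu$. It follows that $\|u\|_{W^{2,3}(\D_{1/2})}\le C\mu$, which proves the claim.
\end{proof}

In particular, solutions of \eqref{inner} are $\CC^1$ and $W^{2,p}_{\rm loc}$ in the open half-disk for all $p<\infty$. This justifies the product rules used below.

\subsection{The minimizing gauge}

\begin{lemma}\label{gauge}
For every $a\in L^2(\D_1^+,\so(n,\C))$ there are $P\in W^{1,2}(\D_1^+,SO(n))$ and $\xi\in W^{1,2}_0(\D_1^+,\so(n))$ such that
\[
P_{\bar z}P^T+PaP^T=i\xi_{\bar z},\qquad\|\nabla\xi\|_{L^2}\le2\|a\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Write $2a=\Theta_1+i\Theta_2$ with $\Theta_j\in\so(n)$, and put $\Theta_j^P=(\partial_jP)P^T+P\Theta_jP^T$. By the direct method, the integral $\int|\Theta^P|^2=\int|\nabla P+P\Theta|^2$ has a minimizer $P\in W^{1,2}(\D_1^+,SO(n))$. Comparison with the identity gives $\|\Theta^P\|_{L^2}\le2\|a\|_{L^2}$.

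Let $A$ be $\so(n)$-valued and smooth on the closed half-disk, and vary $P$ to $e^{tA}P$. The derivative of $\Theta_j^P$ at $t=0$ is $\partial_jA+[A,\Theta_j^P]$, and the commutator is orthogonal to $\Theta_j^P$. Therefore $\int\Theta^P\cdot\nabla A=0$.

So $\Theta^P$, extended by zero, is divergence free in $\C$. It equals $(-\xi_y,\xi_x)$ for some $\xi$ which vanishes outside the half-disk. Finally, $\frac12(\Theta_1^P+i\Theta_2^P)=i\xi_{\bar z}$.
\end{proof}

\subsection{Some auxiliary results from function theory}
Suppose that $V\in L^2(\D_r^+,\C^n)$ and $V_{\bar z}\in L^1(\D_r^+)$. For $\psi\in\T_r+i\T_r$ put
\[
\ell_V(\psi)=\int_{\D_r^+}V\cdot\psi_{\bar z}+V_{\bar z}\cdot\psi .
\]
For smooth $V$ this equals $-\frac i2\int_{I_r}V\cdot\psi$. Accordingly, we call $V$ \emph{real on $I_r$} if $\re\ell_V(\psi)=0$ for all $\psi\in\T_r$.

\begin{lemma}\label{reflect}
Let $V$ be real on $I_r$. Extend $V$ and $G=V_{\bar z}$ to $\D_r$ by $V(\bar z)=\overline{V(z)}$ and $G(\bar z)=\overline{G(z)}$. Then $V_{\bar z}=G$ in the sense of distributions in $\D_r$.
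\end{lemma}

\begin{proof}
Let $\psi\in\CC_0^\infty(\D_r,\R^n)$ and $\psi^*(z)=\psi(\bar z)$. Since $\psi-\psi^*$ vanishes on $I_r$, a cut-off argument gives $\ell_V(\psi^*)=\ell_V(\psi)$. Hence
\[
\int_{\D_r}V\cdot\psi_{\bar z}+G\cdot\psi=\ell_V(\psi)+\overline{\ell_V(\psi^*)}=2\re\ell_V(\psi)=0.\qedhere
\]
\end{proof}

We denote by $\mathcal CG=\frac1{\pi z}*G$ the Cauchy transform of a compactly supported function $G$. It satisfies $(\mathcal CG)_{\bar z}=G$ and $\|\mathcal CG\|_{L^1(\D_1)}\le C\|G\|_{L^1}$. Locally, $\mathcal C$ maps $L^p$ into $W^{1,p}$ for $1<p<\infty$, and $\CC^{j-1,\alpha}$ into $\CC^{j,\alpha}$ for $j\ge1$ and $0<\alpha<1$.

\section{Proof of H\"older continuity}\label{holder}

The hypotheses of Theorem~\ref{main} are invariant under real translations and dilations of $z$. Until Proposition~\ref{decay} we assume that they hold in $\D_8^+$ and that
\begin{equation}\label{small}
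\|\nabla u\|_{L^2(\D_8^+)}\le\varepsilon\le\varepsilon_1 .
\end{equation}
Here $\varepsilon_1\le\varepsilon_0$ is a small constant, fixed after the next lemma. Put
\[
M=\sup\Big\{\frac1\rho\int_{\D^+(x,\rho)}|\nabla u| :\ x\in\R,\ |x|+\rho\le8\Big\}.
\]
By the Cauchy--Schwarz inequality, $M\le C\varepsilon$.

\begin{lemma}\label{basic}
In $\D_2^+$ we have $|\nabla u|\le CM/y$ and $\dist(u,S)\le CM$. Moreover,
\begin{equation}\label{hardy}
\big\||\varphi|\,|\nabla u|\big\|_{L^2}\le CM\|\nabla\varphi\|_{L^2},\qquad\varphi\in W^{1,2}_0(\D_2^+).
\end{equation}
\end{lemma}

\begin{proof}
Let $z=x+iy\in\D_2^+$. Then $\D(z,y)\subset\D^+(x,2y)\subset\D_8^+$, so Lemma~\ref{interior} gives $|\nabla u|\le CM/y$ in $\D(z,y/2)$.

Let $c$ be the mean of $u$ over $\D^+(x,2y)$. By the Poincar\'e and trace inequalities in $W^{1,1}$, the means of $|u-c|$ over this half-disk and over its diameter are at most $CM$. The second bound gives $\dist(c,S)\le CM$. The first, together with the gradient bound, gives $|u(z)-c|\le CM$.

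Inequality \eqref{hardy} follows from the gradient bound and Hardy's inequality $\|\varphi/y\|_{L^2}\le2\|\varphi_y\|_{L^2}$.
\end{proof}

Choose $\varepsilon_1$ so small that $u(\D_2^+)$ lies in a fixed thin tubular neighborhood of $S$. There the nearest point projection $\pi_S$ is $\CC^1$, and
\begin{equation}\label{Dpi}
|D\pi_S(p)-\Pi(\pi_S(p))|\le C\dist(p,S).
\end{equation}
From now on $\Pi$, $\Pi^\perp=1-\Pi$ and $B=\Pi\B\Pi$ are evaluated at $\pi_S(u(z))$, and $\Lambda$ is given by \eqref{Lambda}. Since $B^T=-B$, we have $1+B^2\ge1-\kappa^2>0$. Hence $\Lambda$ is well defined, commutes with $\Pi$, and satisfies
\begin{equation}\label{orth}
\Lambda^T\Lambda=(1-iB)(1+B^2)^{-1}(1+iB)=1 .
\end{equation}
All these matrices are bounded, and their gradients are bounded by $C|\nabla u|$.

\begin{lemma}\label{real}
The functions $V=\Lambda\Pi u_z$ and $W=i\Pi^\perp u_z$ are real on $I_2$.
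\end{lemma}

\begin{proof}
Both functions are in $L^2$, and their $\bar z$-derivatives are bounded by $C|\nabla u|^2$. We first show that
\begin{equation}\label{normaltrace}
J(u,\chi)=0\quad\text{if }\chi\in\T_2\text{ and }\chi\perp T_uS\text{ a.e.\ on }I_2 .
\end{equation}
For small $\delta>0$ put $v^\delta(z)=\pi_S(u(z+i\delta))$ and $\chi^\delta=\Pi^\perp(v^\delta)\chi$. Near the support of $\chi$, the map $v^\delta$ is $\CC^1$ up to the real axis, and $v^\delta_x\cdot\chi^\delta=0$. So $J(v^\delta,\chi^\delta)=0$. As $\delta\to0$, these two maps converge there in $W^{1,2}$ to $\pi_S(u)$ and $\Pi^\perp\chi$. The limits have the same traces as $u$ and $\chi$, and \eqref{normaltrace} follows.

For $\chi\in\T_2+i\T_2$, direct computation gives
\begin{equation}\label{ell}
4\ell_{u_z}(\chi)=\int(\nabla u\cdot\nabla\chi+\Delta u\cdot\chi)+iJ(u,\chi).
\end{equation}
Let $\psi\in\T_2$. Since $\ell_W(\psi)=i\ell_{u_z}(\Pi^\perp\psi)$, we get $4\re\ell_W(\psi)=-J(u,\Pi^\perp\psi)=0$.

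Next put $\varphi=(1+B^2)^{-1/2}\Pi\psi\in\T_2$. Its trace is tangent to $S$, and $\Pi\Lambda^T\psi=\varphi-iB\varphi$. Hence $\ell_V(\psi)=\ell_{u_z}(\varphi-iB\varphi)$, and \eqref{ell} gives
\[
4\re\ell_V(\psi)=\int(\nabla u\cdot\nabla\varphi+\Delta u\cdot\varphi)+J(u,B\varphi).
\]
The trace of $\B(u)\varphi-B\varphi$ is normal to $S$. So the right-hand side vanishes, by \eqref{weak} and \eqref{normaltrace}.
\end{proof}

We now estimate the normal component.

\begin{lemma}\label{normal}
For $0<\theta\le1/2$ we have
\[
\|\Pi^\perp\nabla u\|_{L^2(\D_1^+)}\le CM,\qquad\int_{\D_\theta^+}|\Pi^\perp\nabla u|\le C(\theta^2+\varepsilon)M .
\]
\end{lemma}

\begin{proof}
Let $Y=u-\pi_S(u)$. Its trace on $I_2$ is zero, and $|Y|\le CM$ in $\D_2^+$. By \eqref{Dpi},
\begin{equation}\label{gradY}
\|\nabla Y-\Pi^\perp\nabla u\|_{L^2(\D_2^+)}\le C\varepsilon M .
\end{equation}
For $\varphi\in\CC_0^\infty(\D_2^+,\R^n)$ we have
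\[
\int\Pi^\perp\nabla u\cdot\nabla\varphi=-\int\Delta u\cdot\Pi^\perp\varphi-\int\nabla u\cdot(\nabla\Pi^\perp)\varphi .
\]
By \eqref{inner} and \eqref{hardy}, the right-hand side is at most
\[
C\int|\nabla u|^2|\varphi|\le C\varepsilon M\|\nabla\varphi\|_{L^2}
\]
in absolute value. Together with \eqref{gradY}, this gives $\|\Delta Y\|_{W^{-1,2}(\D_2^+)}\le C\varepsilon M$.

Hence $Y=Y_0+Y_1$, where $Y_1\in W_0^{1,2}(\D_2^+)$, $\|\nabla Y_1\|_{L^2}\le C\varepsilon M$, and $Y_0$ is harmonic. The trace of $Y_0$ on $I_2$ is zero, and $\|Y_0\|_{L^2}\le CM$. By odd reflection, $|\nabla Y_0|\le CM$ in $\D_1^+$. Since $\|\Pi^\perp\nabla u-\nabla Y_0\|_{L^2}\le C\varepsilon M$, both inequalities follow.
\end{proof}

The corresponding estimate of the tangential component is the main step. It is proved in Section~\ref{keysec}.

\begin{lemma}[The key lemma]\label{key}
For $0<\theta\le1/2$ we have
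\[
\int_{\D_\theta^+}|\Pi\nabla u|\le C(\theta^2+\varepsilon)M .
\]
\end{lemma}

\begin{proposition}\label{decay}
Under the hypotheses of Theorem~\ref{main}, the function $y^{1-\gamma}|\nabla u|$ is bounded in $\D_r^+$ for all $\gamma,r\in(0,1)$. Consequently $u\in\CC^\gamma(\overline{\D_r^+})$, and $\nabla u\in L^p(\D_r^+)$ for all $p<\infty$.
\end{proposition}

\begin{proof}
For real $x$ define
\[
\mathcal M(x,s)=\sup\Big\{\frac1\rho\int_{\D^+(x',\rho)}|\nabla u| :\ x'\in\R,\ |x'-x|+\rho\le s\Big\}.
\]
Suppose that $\D^+(x,s)\subset\D_1^+$ and $\|\nabla u\|_{L^2(\D^+(x,s))}\le\varepsilon\le\varepsilon_1$. Let $\sigma\le1/32$ and $\theta=16\sigma$. If $|x'-x|+\rho\le\sigma s$, then $\D^+(x',8\rho/\theta)\subset\D^+(x,s)$. Apply Lemmas~\ref{normal} and \ref{key} to the map $z\mapsto u(x'+\rho z/\theta)$, divide by $\theta$, and take the supremum over $x'$ and $\rho$. This gives
\[
\mathcal M(x,\sigma s)\le C(\sigma+\varepsilon/\sigma)\mathcal M(x,s).
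\]
Choose first $\sigma$ and then $\varepsilon$ so that $C(\sigma+\varepsilon/\sigma)\le\sigma^\gamma$.

There is $s_0>0$ such that the smallness condition holds for all $|x|\le r$ and $s\le s_0$. Iteration yields $\mathcal M(x,s)\le C's^\gamma$ for these $x$ and $s$, where $C'$ may depend on $u$, $r$ and $\gamma$. By Lemma~\ref{interior},
\[
|\nabla u(x+iy)|\le C\mathcal M(x,2y)/y\le C''y^{\gamma-1}\qquad\text{if }2y\le s_0 .
\]
Away from $I_1$ the map $u$ is $\CC^1$, so the first assertion is proved. H\"older continuity follows by integration, as in the Hardy--Littlewood theorem. Finally, $y^{\gamma-1}\in L^p$ if $p(1-\gamma)<1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{smooth}

Fix $x_0\in I_1$. After a translation and a dilation we may assume that $x_0=0$, that \eqref{small} holds, and that $\nabla u\in L^p(\D_2^+)$ for all $p<\infty$. Put
\begin{equation}\label{defT}
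T=\Lambda\Pi+i\Pi^\perp,\qquad X=Tu_z=V+W .
\end{equation}
The matrix $T$ has the inverse $\Lambda^T\Pi-i\Pi^\perp$. Both $T$ and $T^{-1}$ belong to $W^{1,p}(\D_2^+)$. Moreover,
\begin{equation}\label{eqX}
X_{\bar z}=T_{\bar z}u_z+\tfrac14T\Delta u,\qquad|X_{\bar z}|\le C|\nabla u|^2 .
\end{equation}

By Lemmas~\ref{real} and \ref{reflect}, $X$ extends to $\D_2$ with $X_{\bar z}\in L^p(\D_2)$. Hence $X\in W^{1,p}(\D_1)$, and so $u_z=T^{-1}X\in W^{1,p}(\D_1^+)$ for all $p<\infty$. This proves the regularity of $u$.

The continuous function $X$ takes real values on $I_1$. Since $u_x$ is tangent to $S$ there,
\[
0=2\im X=(1+B^2)^{-1/2}(Bu_x-\Pi u_y),
\]
which is \eqref{formal}.

Now $\nabla u$ is bounded near $0$. By \eqref{eqX} and reflection, $X_{\bar z}=AX$ in a full disk about $0$, for some bounded matrix function $A$. In a small disk $\D_\rho$, the equation $\Phi=1+\mathcal C(\mathbf 1_{\D_\rho}A\Phi)$ has a solution uniformly close to the identity, by the contraction principle. This solution belongs to $W^{1,p}(\D_\rho)$ and satisfies $\Phi_{\bar z}=A\Phi$. Therefore $\Phi^{-1}X$ is holomorphic. So either \eqref{expansion} holds, or $u_z$ vanishes near $x_0$.

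By Lemma~\ref{anti}, the same alternative holds at interior points. Since the half-disk is connected, the second case forces $u$ to be constant. \qed

\section{Proof of Theorem~\ref{variational} and Corollary~\ref{capillary}}\label{higher}

\begin{proof}[Proof of Theorem~\ref{variational}]
The product rule gives, almost everywhere,
\begin{multline}\label{cartan}
(\partial_\varphi\omega)(u_x,u_y)+\omega(\varphi_x,u_y)+\omega(u_x,\varphi_y)\\
=d\omega(\varphi,u_x,u_y)+u_x\cdot(\B(u)\varphi)_y-u_y\cdot(\B(u)\varphi)_x .
\end{multline}
So \eqref{critical} reads
\begin{equation}\label{critical2}
\int\big(\nabla u\cdot\nabla\varphi+d\omega(\varphi,u_x,u_y)\big)+J(u,\B(u)\varphi)=0 .
\end{equation}
Let $\Pi_N$ be the projection onto $T_uN$, and let $A_N$ be the second fundamental form of $N$. Taking $\varphi=\Pi_N\psi$ with $\psi\in\CC_0^\infty(\D_1^+,\R^n)$, we obtain
\begin{equation}\label{EL}
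\Delta u=A_N(u_x,u_x)+A_N(u_y,u_y)+h,
\end{equation}
where $h\in T_uN$ is defined by $h\cdot v=d\omega(v,u_x,u_y)$ for $v\in T_uN$. Every term on the right is orthogonal to $u_x$ and $u_y$, and is bounded by a constant times $|\nabla u|^2$. This gives \eqref{inner}.

Let $\varphi\in\T_1$ have trace tangent to $S$. By \eqref{critical2} and \eqref{EL}, identity \eqref{weak} holds for $\Pi_N\varphi$. It also holds for $\varphi-\Pi_N\varphi$, since this function is bounded and has zero trace. So \eqref{weak} holds for $\varphi$, and Theorem~\ref{main} applies.

For the last assertion we use induction, starting from $u\in\CC^{1,\alpha}$. Suppose that $u$ is $\CC^{j,\alpha}$ up to $I_1$, where $1\le j\le k-1$, and use the notation \eqref{defT} near a boundary point. The matrices $T^{\pm1}$ are $\CC^{k-1,\alpha}$ functions of $u$, so they are $\CC^{j,\alpha}$. By \eqref{EL} and \eqref{eqX}, $X_{\bar z}$ is $\CC^{j-1,\alpha}$ up to the real axis.

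Extend $X_{\bar z}$ from a smaller half-disk to a compactly supported function $G\in\CC^{j-1,\alpha}(\C)$. Then $X-\mathcal CG$ is holomorphic in that half-disk and continuous up to the real axis. On the axis its imaginary part equals $-\im\mathcal CG$, which is $\CC^{j,\alpha}$. By Privalov's theorem, $X$ is $\CC^{j,\alpha}$ up to the axis. Hence so is $u_z=T^{-1}X$. Together with the interior Schauder estimates, this gives $u\in\CC^{j+1,\alpha}$ and completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{capillary}]
Extend $\cos\vartheta\,\nu$ to a bounded Lipschitz field $b$ on $\R^3$, and put $\B w=b\wedge w$. Then $\kappa=\max|\cos\vartheta|<1$. The equation implies \eqref{inner}, so Theorem~\ref{main} applies. By \eqref{expansion}, the zeros of $\nabla u$ on $I_1$ are isolated. At the other points of $I_1$,
\[
(u_x\wedge u_y)\cdot\nu=(\nu\wedge u_x)\cdot u_y=\cos\vartheta\,|u_x|^2 .
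\]
For conformal $u$ we have $|u_x\wedge u_y|=|u_x|^2$, so this is the stated angle.
\end{proof}

\section{Proof of the key lemma (Lemma~\ref{key})}\label{keysec}

We keep the assumption \eqref{small} and the notation of Section~\ref{holder}. From that section we use only Lemmas~\ref{basic}, \ref{real} and \ref{normal}. Unless another domain is shown, norms are taken over $\D_1^+$.

\emph{Step 1: the equation for $V$.} Differentiating $\Pi^2=\Pi$ gives $\Pi\,\Pi_{\bar z}\Pi=0$, and so $\Pi_{\bar z}\Pi=[\Pi_{\bar z},\Pi]\Pi$. By Lemma~\ref{anti},
\[
(\Pi u_z)_{\bar z}=a_1\Pi u_z+(\Pi_{\bar z}+\Pi a_0)\Pi^\perp u_z,\qquad a_1=[\Pi_{\bar z},\Pi]+\Pi a_0\Pi .
\]
The commutator of two symmetric matrices is antisymmetric, so $a_1\in\so(n,\C)$. Using \eqref{orth}, we get
\begin{equation}\label{eqV}
V_{\bar z}=aV+R,
\end{equation}
where
\[
a=\Lambda_{\bar z}\Lambda^T+\Lambda a_1\Lambda^T,\qquad R=\Lambda(\Pi_{\bar z}+\Pi a_0)\Pi^\perp u_z .
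\]
Differentiating $\Lambda\Lambda^T=1$ shows that $a\in\so(n,\C)$. Also $|a|\le C|\nabla u|$ and $|R|\le C|\nabla u|\,|\Pi^\perp\nabla u|$. By \eqref{small} and Lemma~\ref{normal},
\begin{equation}\label{aR}
\|a\|_{L^2}\le C\varepsilon,\qquad\|R\|_{L^1}\le C\varepsilon M .
\end{equation}

\emph{Step 2: a real rotation.} Take $P$ and $\xi$ from Lemma~\ref{gauge}, and put $U=PV$. Then $\|\nabla\xi\|_{L^2}\le C\varepsilon$, and \eqref{eqV} becomes
\begin{equation}\label{eqU}
U_{\bar z}=i\xi_{\bar z}U+PR .
\end{equation}
In particular,
\[
|U|\le C|\nabla u|,\qquad|U_{\bar z}|\le C(|\nabla\xi|+|\nabla u|)|\nabla u| .
\]
For $\psi\in\T_1$ we have $\ell_U(\psi)=\ell_V(P^T\psi)$. Since $P$ is real, $P^T\psi\in\T_1$. So $U$ is real on $I_1$, by Lemma~\ref{real}.

By \eqref{hardy}, every matrix function $\zeta\in W_0^{1,2}(\D_1^+)$ satisfies
\begin{equation}\label{zeta}
\|\zeta U\|_{L^2}\le CM\|\nabla\zeta\|_{L^2},\qquad\|\zeta U_{\bar z}\|_{L^1}\le C\varepsilon M\|\nabla\zeta\|_{L^2}.
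\end{equation}

\emph{Step 3: removal of the critical term.} Put $Z=U-i\xi U$. By \eqref{eqU},
\[
Z_{\bar z}=PR-i\xi U_{\bar z}.
\]
From \eqref{aR} and \eqref{zeta} we obtain
\begin{equation}\label{estZ}
\|Z-U\|_{L^2}\le C\varepsilon M,\qquad\|Z_{\bar z}\|_{L^1}\le C\varepsilon M,\qquad\|Z\|_{L^1}\le CM .
\end{equation}

We claim that $Z$ is real on $I_1$. Choose $\xi_j\in\CC_0^\infty(\D_1^+)$ with $\xi_j\to\xi$ in $W^{1,2}$. The function $\xi_jU$ has compact support and belongs to $W^{1,2}$, so $\ell_{\xi_jU}=0$. Apply \eqref{zeta} to $\zeta=\xi_j-\xi$, and recall that $U\in L^2$. This shows that $\xi_jU\to\xi U$ in $L^2$ and $(\xi_jU)_{\bar z}\to(\xi U)_{\bar z}$ in $L^1$. Hence $\ell_{\xi U}=0$ and $\ell_Z=\ell_U$, which proves the claim.

\emph{Step 4: reflection.} By Lemma~\ref{reflect}, $Z$ extends to $\D_1$, where $G=Z_{\bar z}$ satisfies $\|G\|_{L^1(\D_1)}\le C\varepsilon M$. Set $G=0$ outside $\D_1$. The function $f=Z-\mathcal CG$ is holomorphic in $\D_1$, and $\|f\|_{L^1(\D_1)}\le CM$. So $|f|\le CM$ in $\D_{1/2}$. For $\theta\le1/2$ we conclude that
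\[
\int_{\D_\theta^+}|U|\le\int_{\D_\theta^+}|f|+\|\mathcal CG\|_{L^1}+\|Z-U\|_{L^1}\le C(\theta^2+\varepsilon)M .
\]
Since $\Pi u_z=\Lambda^TP^TU$, we have $|\Pi\nabla u|\le C|U|$, and the key lemma follows. \qed

\section{Concluding remark}\label{last}

In the interior, Rivi\`ere's theorem needs only an antisymmetric potential in $L^2$. At a non-perpendicular free boundary this is not enough, even for a flat support and constant $\B$.

\begin{remark}
Let $S=\R^2=\C$, and let $\B$ be multiplication by $i\beta$, where $0<\beta<1$. This pair is admissible. For $z=re^{i\theta}$ put $t=\log(1/r)$ and
\[
u=\log t-\frac{i\beta\theta}{t}+\frac{\beta^2\theta^2(\theta-\pi)}{\pi t^2}.
\]
Direct differentiation gives $u_\theta=-i\beta u_t$ for $\theta=0$ and $\theta=\pi$. This is the boundary condition $u_y=i\beta u_x$. Moreover,
\[
u_t=t^{-1}+O(t^{-2}),\qquad u_\theta=-i\beta t^{-1}+O(t^{-2}),\qquad r^2\Delta u=O(t^{-2}).
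\]
So in a small half-disk both singular values of $Du$ are comparable to $1/(rt)$. Hence $u\in W^{1,2}$, and $|\Delta u|$ is bounded by a constant times $|\nabla u|^2$.

The real vector field $(b_1,b_2)=(Du)^{-1}(-i\Delta u)$ is $O(1/(rt))$, so it belongs to $L^2$. It satisfies $\Delta u=ib_1u_x+ib_2u_y$, which is a system with an antisymmetric $L^2$ potential. The cut-off argument of Remark~\ref{point} gives \eqref{weak}. Nevertheless $u$ is unbounded, like the interior example of Frehse \cite{Fr}. The only hypothesis of Theorem~\ref{main} that fails is the orthogonality in \eqref{inner}, that is, the holomorphy of the Hopf differential.
\end{remark}

We have treated only supports without boundary. If $S$ has an edge, then \eqref{critical} becomes a variational inequality, and Lemma~\ref{real} is no longer available. M\"uller \cite{Mu2} proved the optimal $\CC^{1,1/2}$ regularity in that setting for continuous stationary surfaces in $\R^3$. Theorem~\ref{variational} suggests the following statement, which we have not proved.

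\begin{conjecture}
Let $N$ and $\omega$ be smooth, let $S\subset N$ be a smooth compact submanifold with boundary, and assume \eqref{kappa}. Then every critical point of \eqref{energy} is $\CC^{1,1/2}$ up to the free boundary.
\end{conjecture}

\end{document}
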